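\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb R}
\newcommand{\cn}{\mathbb C}
\newcommand{\zn}{\mathbb Z}
\newcommand{\Be}{\mathcal O^2}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Sol}{\mathcal S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Harmonic morphisms to surfaces]{Compactness, finiteness and Hartogs
extension for harmonic morphisms to surfaces}
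\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that harmonic morphisms from real analytic Riemannian manifolds to
surfaces obey three global principles of complex analysis, in every
dimension. A sequence of bounded energy has a meromorphic limit and
concentrates on a real analytic minimal variety. On a compact manifold the
energy spectrum is discrete, and there are finitely many deformation classes
below each energy level. Finally, Hartogs' extension theorem holds for
complex-valued harmonic morphisms on convex manifolds of dimension at least
three, in particular on symmetric spaces of non-compact type.
\end{abstract}

\maketitle

\section{Introduction}

A map $\phi$ from a Riemannian manifold to a Riemann surface is a
\emph{harmonic morphism} if, in local complex coordinates on the surface,
both $\phi$ and $\phi^2$ are harmonic. Holomorphic maps from K\"ahler
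manifolds have this property. In general the domain has no complex
structure, and one is left with an over-determined non-linear system whose
solutions have minimal regular fibres.

Much work has gone into finding solutions on symmetric spaces. It was
conjectured, see \cite{GS1}, that every irreducible Riemannian symmetric
space of dimension at least two carries local complex-valued solutions, and
global ones if it is of non-compact type. Gudmundsson and Svensson settled
all cases but one dual pair, see \cite{GS1,GS2}, and Burstall \cite{Bur}
completed the proof. The solutions of \cite{GS1} are \emph{quotients} $P/Q$
of explicit functions, an idea which led to the eigenfamilies of
\cite{GSa,RS}.

Far less is known about the set of \emph{all} solutions on a given manifold.
There is a structure theory in dimension three, see \cite{BW}, and for
Einstein $4$-manifolds, see \cite{Woo,Vil}. It depends on the fibres being
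geodesics in the first case, and on twistor theory in the second.

Here we treat an arbitrary real analytic Riemannian manifold $M$, of any
dimension, and prove the following.
\begin{enumerate}
\item \emph{Compactness} (Theorem \ref{theo:compactness}). After passing to
a subsequence, harmonic morphisms $M\to S^2$ of bounded energy are locally
quotients $P_j/Q_j$ of real analytic functions which converge in a fixed
complex neighbourhood. The limit map is smooth outside a real analytic set
of codimension at least four. The lost energy is carried by a real analytic
minimal variety of codimension two.
\item \emph{Finiteness} (Theorem \ref{theo:finite}). If $M$ is compact, then
the harmonic morphisms $M\to S^2$ of energy at most $E$ have finitely many
energies and form finitely many deformation classes. If $b_1(M)=0$, they are
all quotients $P/Q$ of sections taken from finitely many finite-dimensional
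spaces.
\item \emph{Hartogs extension} (Theorem \ref{theo:hartogs}). If
$\dim M\ge3$ and $M$ has a strictly convex exhaustion function, then every
complex-valued harmonic morphism on the connected complement of a compact
set extends to $M$.
\end{enumerate}
Thus the quotient form of the known examples is forced by the equations,
even when there is no symmetry. By (3), a solution given near infinity on a
symmetric space of non-compact type and dimension at least three is always
globally defined.

For general harmonic maps, the concentration set of a sequence of bounded
energy is rectifiable \cite{Lin}, and there is an energy identity
\cite{LR,NV}. These results give no analytic structure to the limit.
Moreover, the energy spectrum need not be discrete, even for maps between
round spheres \cite{FHW}.

Our approach is to study a single fibre of $\phi$, as the zero divisor of a
function $P$ whose logarithm is harmonic. The key result, Theorem
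\ref{theo:extension}, states that such a function extends to a complex
neighbourhood of $M$ whose size depends only on a bound for the area of the
divisor. This is a non-linear relative of Zerner's theorem \cite{Zer}. It
allows us to use Bishop's compactness theorem \cite{Bis}, and to imitate the
finite-dimensionality arguments of Douady and Barlet \cite{Dou,Bar}. In the
proof of (3) we fill in the fibres one at a time, starting from the empty
ones, much as in the work of Harvey and Lawson \cite{HL}.

Throughout, $(M,g)$ is connected, real analytic and of dimension $m\ge2$. We
make no claim for metrics which are only smooth. The Riemann sphere $S^2$
has curvature one, and the energy of $\phi$ is $\frac12\int|d\phi|^2$.

\section{Harmonic morphisms}

We write $\tau$ for the Laplacian and
$\kappa(\phi,\psi)=g(\grad\phi,\grad\psi)$, extended complex bilinearly. In
a complex coordinate on the codomain, the equations of a harmonic morphism
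are
$$\tau(\phi)=0\quad\text{and}\quad\kappa(\phi,\phi)=0.$$
Their solutions are real analytic. For the general theory we refer to
\cite{BW}.

Let $M^\cn$ be a complexification of $M$. For an open set $U\Subset M$ and
small $\eta>0$ we have the tube
$$U_\eta=\{\exp_x(iy)\ |\ x\in U,\ y\in T_xM,\ |y|<\eta\}\subset M^\cn.$$
By $\Be(\Omega)$ we denote the Hilbert space of square integrable
holomorphic functions, or sections, on $\Omega\subset M^\cn$. In a
complexified chart $z=x+iy$ the operator $\sqrt{\det g}\,\tau$ extends to
$$L=\partial_i\,a^{ij}\partial_j,\qquad a^{ij}=\sqrt{\det g}\,g^{ij},\qquad
\partial_j=\partial/\partial z_j.$$
We need two classical facts on this linear operator. The first is the
uniform Cauchy--Kovalevskaya theorem, see \cite[Section 9.4]{Hor}, and the
second is the usual analytic estimate for elliptic equations. Here
$\Delta(q,\rho)$ is the polydisc of radius $\rho$ about $q$.

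\begin{theorem}\label{theo:CK}
There is a constant $\delta=\delta(m)\in(0,1)$ with the following property.
Suppose that $\|a-I\|\le1/2$ on $\Delta(q,2\rho)$ and put
$$\Gamma=\{z_1=q_1\}\cap\overline{\Delta(q,\rho)},\qquad
\hat\Gamma=\Delta(q,\delta\rho).$$
Given holomorphic Cauchy data on $\Gamma$ and a bounded holomorphic function
$f$ on $\Delta(q,\rho)$, the equation $Lu=f$ has a unique holomorphic
solution on $\hat\Gamma$. It is bounded, and depends linearly and
continuously on the data in the supremum norms.
\end{theorem}

We call $\Gamma$ a \emph{Cauchy disc} with centre $q$.

\begin{theorem}\label{theo:linear}
For $V\Subset U$ there is an $\eta>0$ such that every harmonic function on
$U$ extends holomorphically to $V_\eta$. Locally uniform convergence on $U$
implies uniform convergence on $V_\eta$.
\end{theorem}

We also use the following consequence of the maximum principle without
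further comment: holomorphic functions which converge locally uniformly
outside a complex hypersurface do so everywhere.

\section{Harmonic divisors}

\begin{definition}
A real analytic function $P\not\equiv0$, with complex values, is
\emph{log-harmonic} if
$$P\,\tau(P)=\kappa(P,P),$$
that is, if $\tau(\log P)=0$ away from its zeros. A \emph{harmonic divisor}
$D$ on $M$ is the germ along $M$ of an effective divisor in $M^\cn$ which
has log-harmonic local defining functions $P_\alpha$. We write $D_j\to D$ if
every point of $M$ has a complex neighbourhood on which log-harmonic
defining functions of the $D_j$ converge uniformly to one of $D$.
\end{definition}

The quotients $P_\alpha/P_\beta$ are locally exponentials of harmonic
functions, and $\log|P_\alpha|$ is subharmonic on $M$. Hence
$$\mu_D=\frac1{2\pi}\,\tau(\log|P_\alpha|)\,d\!\vol$$
is a well-defined positive measure, the \emph{mass} of $D$. Its support is
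the real zero set $|D|$. For the divisor of a function $P$ we also write
$\mu_P$.

Let $\phi:M\to N$ be a non-constant harmonic morphism to a Riemann surface
with a conformal metric. Each $w\in N$ gives a harmonic divisor, the
\emph{fibre} $F_w$. Near $\phi^{-1}(w)$ it is defined by $\zeta\circ\phi$,
where $\zeta$ is a coordinate centred at $w$. By horizontal conformality,
the mass of a regular fibre is its area measure. The coarea formula then
reads
\begin{equation}\label{eq:coarea}
\tfrac12|d\phi|^2\,d\!\vol=\int_N\mu_{F_w}\,dw.
\end{equation}

\begin{lemma}\label{lem:basic}
Harmonic divisors have the following properties.
\begin{enumerate}
\item[(i)] An effective divisor contained in a harmonic divisor is harmonic.
\item[(ii)] On a contractible manifold, a harmonic divisor is defined by a
single log-harmonic function.
\item[(iii)] If $P_j\to P$ and $P_j'\to P'$ near a point in $M^\cn$, where
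all these functions are log-harmonic and $P_j,P'_j$ define the same divisor,
then the $P_j/P'_j$ converge to a unit.
\item[(iv)] If $D_j\to D$, then $\mu_{D_j}\to\mu_D$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P=\prod f_i^{k_i}$ be the factorization of a log-harmonic germ.
Since $\sum k_iL\log f_i=0$, the poles of each $L\log f_i$ lie in a set of
codimension two, so this function is holomorphic. Solving $Lh=-L\log f_i$,
we obtain a log-harmonic germ $e^hf_i$.

(ii) There are smooth functions $u_\alpha$ without zeros such that the
$u_\alpha P_\alpha$ patch together. So do the smooth functions
$\tau(\log u_\alpha)$. As the manifold is not compact, we can solve
$\tau(h)=\tau(\log u_\alpha)$. Then $e^{-h}u_\alpha P_\alpha$ is as
required.

(iii) On a fixed real ball we have $P_j=e^{h_j}P'_j$ with $h_j$ harmonic. By
Theorem \ref{theo:linear} this holds on a fixed complex neighbourhood. There
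the functions $e^{\pm h_j}$ converge outside $\{PP'=0\}$, hence everywhere.

(iv) By Weierstrass preparation, the functions $\log|P_j|$ are locally
bounded in $L^2(M)$. They converge almost everywhere, hence in
$L^1_{loc}$.
\end{proof}

\begin{theorem}\label{theo:stationary}
The mass of a harmonic divisor $D$ is carried by the set $Z$ of points near
which $|D|$ is a submanifold of codimension two. It is stationary, in the
sense that
$$\int\dv_ZX\,d\mu_D=0$$
for every vector field $X$ of compact support.
\end{theorem}

Theorem \ref{theo:stationary} is proved in Appendix \ref{app:A}. Our key
result is the following.

\begin{theorem}\label{theo:extension}
Let $V\Subset U\Subset M$ be open and $A>0$. There are constants
$\eta_0,c,C>0$ such that the following holds for every log-harmonic function
$P_0$ on $U$ with $\mu_{P_0}(U)\le A$.
\begin{enumerate}
\item[(i)] The function $P_0$ extends holomorphically to $V_{\eta_0}$, and
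its zero divisor there has volume at most $C$.
\item[(ii)] If $\eta\le\eta_0$ and $P_0\in\Be(U_\eta)$, then there is a
holomorphic map $\E$ from a neighbourhood of $P_0$ in $\Be(U_\eta)$ to
$\Be(V_{(1+c)\eta})$ such that $\E(P)=P$ on $V$ whenever $P$ is
log-harmonic.
\end{enumerate}
\end{theorem}

Theorem \ref{theo:extension} is proved in Appendix \ref{app:B}.

\begin{theorem}\label{theo:divisors}
Every sequence of harmonic divisors of locally bounded mass has a convergent
subsequence.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:basic} (iii) and a diagonal argument, we may work near one
point. By Lemma \ref{lem:basic} (ii) and Theorem \ref{theo:extension}, the
divisors have log-harmonic defining functions $P_j$ on a fixed complex ball,
with zero divisors of bounded volume. By Bishop's theorem \cite{Bis}, a
subsequence of the zero sets converges to a hypersurface or to the empty
set.

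Choose a small polydisc $\Delta'\times\{|\zeta|<r\}$ about the point such
that the limit misses $\overline{\Delta'}\times\{|\zeta|=r\}$. The
Weierstrass polynomials $W_j$ of $P_j$ in $\zeta$ have bounded degrees and
roots, so a subsequence converges to a monic polynomial $W$. The functions
$L\log W_j=-L\log(P_j/W_j)$ are holomorphic and converge outside $\{W=0\}$,
hence everywhere. Theorem \ref{theo:CK} gives convergent solutions of
$Lh_j=-L\log W_j$ on a fixed neighbourhood of the point. The log-harmonic
functions $e^{h_j}W_j$ have a non-zero limit.
\end{proof}

\section{Limits of harmonic morphisms}

In this section we describe how harmonic morphisms can degenerate.

\begin{theorem}\label{theo:compactness}
Let $\phi_j:M\to S^2$ be harmonic morphisms of locally bounded energy. After
passing to a subsequence, the following statements hold.
\begin{enumerate}
\item[(i)] Every point of $M$ has a complex neighbourhood on which there are
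holomorphic functions $P_j,Q_j$, without common real zeros, such that
$\phi_j=P_j/Q_j$ and $(P_j,Q_j)\to(P,Q)\not\equiv(0,0)$ uniformly. In
particular, $\phi_j\to\phi=P/Q$ smoothly outside $\{P=Q=0\}$.
\item[(ii)] The limit $\phi$ extends to a harmonic morphism outside a real
analytic set of codimension at least four.
\item[(iii)] There is a harmonic divisor $D$ on $M$ such that, as measures,
$$\tfrac12|d\phi_j|^2\,d\!\vol\ \longrightarrow\
\tfrac12|d\phi|^2\,d\!\vol+4\pi\mu_D.$$
\end{enumerate}
\end{theorem}

Both kinds of singularity occur for the maps $z_1^2/(z_1z_2+1/j)$ on
$\cn^2$. Here $\phi=z_1/z_2$ and $D=\{z_1=0\}$.

\begin{proof}
(i) We may assume that the maps are non-constant, and work on a small ball.
Fix three disjoint closed discs in $S^2$. By \eqref{eq:coarea}, each
$\phi_j$ has a fibre of uniformly bounded mass over each disc. After
composing with a convergent sequence of M\"obius transformations, these are
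the fibres over $0$, $1$ and $\infty$. By Theorem \ref{theo:divisors}, the
fibres over $\infty$ have log-harmonic defining functions
$Q_j\to Q\not\equiv0$. Put $P_j=\phi_jQ_j$.

The functions $P_j$, $P_j-Q_j$ and $Q_j$ are log-harmonic of bounded mass.
They therefore extend to a fixed complex ball, and we may assume that their
zero sets converge to subsets of a hypersurface $H$. On each compact set
disjoint from $H$, the quotients $P_j/Q_j$ eventually omit three values. By
Montel's theorem a subsequence converges outside $H$, either to a
holomorphic function or to the constant $\infty$. We exclude the second case
by interchanging the roles of $0$ and $\infty$. Then the $P_j$ converge
outside $H$, hence everywhere.

(ii) Locally we write $(P,Q)=(RP',RQ')$ with $P'$ and $Q'$ coprime. All
non-zero linear combinations of $P$ and $Q$ are log-harmonic. By Lemma
\ref{lem:basic} (i) we may take $R$, and so all non-zero combinations of
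$P'$ and $Q'$, to be log-harmonic. The map $\phi$ is holomorphic, with
values in $S^2$, outside the set $B=\{P'=Q'=0\}$ of complex codimension two.

We claim that the conormal planes of $B$ are totally isotropic. Otherwise,
near some regular point, $B$ lies in a smooth non-characteristic
hypersurface $S$. The level sets of $\phi$ are characteristic, so $\phi|_S$
is not constant. At a generic point of $B$ either $\phi|_S$ or $1/\phi|_S$
is holomorphic, say the former. The equation $\kappa(\phi,\phi)=0$ is a
monic quadratic equation, with holomorphic coefficients, for the transversal
derivative of $\phi$ along $S$. So this derivative is holomorphic too. By
existence and uniqueness for the Cauchy problem, $\phi$ is holomorphic near
the point in $M^\cn$. This contradicts the definition of $B$.

Now let $Y\subset B\cap M$ be a real analytic submanifold of codimension $k$
in $M$. At a generic point of $Y$, Whitney's condition (a) shows that the
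complexified conormal space of $Y$ contains a limit of conormal planes of
$B$. A non-degenerate space which contains a totally isotropic plane has
dimension at least four. Hence $k\ge4$.

(iii) Since $\phi_j$ is a harmonic morphism and $Q_j$ is log-harmonic,
$$\tfrac12|d\phi_j|^2=\tau\log(1+|\phi_j|^2)=\tau\log(|P_j|^2+|Q_j|^2)$$
where $Q_j\ne0$. The outer terms agree everywhere by continuity. As in Lemma
\ref{lem:basic} (iv), they converge as measures to
$$\tau\log(|P|^2+|Q|^2)=4\pi\mu_R+\tau\log(|P'|^2+|Q'|^2).$$
Outside $B$ the last term is $\frac12|d\phi|^2$. Averaging $\log|P'-wQ'|$
over $w\in S^2$ shows that this term equals $\int\mu_{P'-wQ'}\,dw$, so it
gives no mass to $B$ by Theorem \ref{theo:stationary}. Finally, the divisor
of $R$ is the fixed part of the limits of the generic fibres, so these local
divisors patch together.
\end{proof}

Harmonic morphisms $\rn^m\to\rn^n$ are polynomial when $n\ge3$, see
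\cite{ABB}. For maps to a surface we obtain the following counterpart.

\begin{corollary}
A harmonic morphism $\phi:\rn^m\to S^2$ whose energy on the ball of radius
$r$ is $O(r^{m-2})$ is a rational function.
\end{corollary}

\begin{proof}
We may assume that $\phi$ is non-constant. By \eqref{eq:coarea} and the
monotonicity formula, almost every fibre has mass $O(r^{m-2})$. We may
assume that this holds over $0,1,\infty$. Let $Q$ be a log-harmonic defining
function of $F_\infty$ and put $P=\phi Q$. Theorem \ref{theo:extension} (i),
applied after rescaling, shows that $P$, $P-Q$ and $Q$ are entire on
$\cn^m$, with zero divisors of volume $O(r^{2m-2})$. By Stoll's theorem, see
\cite{Bis}, these divisors are algebraic. By Picard's theorem, $P/Q$ is
rational of bounded degree on generic lines, and hence rational.
\end{proof}

\section{The compact case}

In this section we assume that $M$ is compact.

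\begin{theorem}\label{theo:finite}
Let $M$ be a compact real analytic Riemannian manifold and $E>0$.
\begin{enumerate}
\item[(i)] For each compact Riemann surface $N$ with a conformal metric,
only finitely many numbers in $[0,E]$ are energies of harmonic morphisms
$M\to N$.
\item[(ii)] The space of harmonic morphisms $M\to S^2$ of energy at most $E$
has finitely many path components in the $C^\infty$-topology. In particular,
it meets only finitely many homotopy classes.
\item[(iii)] If $b_1(M)=0$, then there are finitely many line bundles on
$M$, each with a finite-dimensional space of real analytic sections, such
that every map in {\rm(ii)} is a quotient of two elements of one of these
spaces.
\end{enumerate}
\end{theorem}

In each topological class of complex line bundles we fix a real analytic
Hermitian bundle with a real analytic unitary connection $\nabla$, for
instance one with harmonic curvature. By a \emph{solution} we mean a real
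analytic section $P\not\equiv0$ such that, away from its zeros,
\begin{equation}\label{eq:solution}
\dv(\nabla P/P)=-\gamma\qquad\text{for some constant }\gamma\in\cn.
\end{equation}
On a small ball choose a real analytic frame $s$ with $\dv(\nabla s/s)=0$
and a function $k$ with $\tau(k)=1$. Then \eqref{eq:solution} says that
$e^{\gamma k}P/s$ is log-harmonic. So the divisor $D$ of a solution is
harmonic. Integrating $\tau(\log|P|)$ over $M$ gives
\begin{equation}\label{eq:mass}
2\pi\mu_D(M)=\Re\gamma\cdot\vol(M).
\end{equation}
Let $\G$ be the group of functions $tu$, where $t\in\cn^*$ and $u:M\to S^1$
is a harmonic map. It acts on the solutions and preserves $\gamma$.

\begin{lemma}\label{lem:gauge}
Every harmonic divisor $D$ is the divisor of a solution $P$, which is unique
up to $\G$. If $D_j\to D$, then for large $j$ the $D_j$ are the divisors of
solutions $P_j$, in the same bundle as $P$, which converge to $P$ on some
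tube about $M$.
\end{lemma}

\begin{proof}
In the bundle of the right topological class there are smooth frames
$u_\alpha$ such that the $u_\alpha P_\alpha$ patch together. The functions
$\dv(\nabla u_\alpha/u_\alpha)$ define a smooth function $f$ on $M$. Let
$-\gamma$ be its mean and solve $\tau(h)=f+\gamma$. The frames
$e^{-h}u_\alpha$ are real analytic by elliptic regularity, and
$e^{-h}u_\alpha P_\alpha$ is a solution. If $u$ is the quotient of two
solutions with the same divisor, then $\dv(du/u)$ is constant, hence zero.
Thus $u\in\G$.

For the last claim write $P=u_\alpha P_\alpha$ on a finite cover, where
$P_{j\alpha}\to P_\alpha$ are defining functions of $D_j$. By Lemma
\ref{lem:basic} (iii), the cocycles $P_{j\alpha}/P_{j\beta}$ converge to
$P_\alpha/P_\beta$. A partition of unity then provides frames
$u_{j\alpha}\to u_\alpha$ such that the $u_{j\alpha}P_{j\alpha}$ patch
together. The corresponding $h_j$, chosen with mean zero, tend to zero. The
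functions $\log(e^{-h_j}u_{j\alpha}/u_\alpha)$ tend to zero, and so do their
constant Laplacians. By Theorem \ref{theo:linear} they tend to zero on fixed
complex neighbourhoods.
\end{proof}

The main step is the following analogue of the existence of the Chow
variety.

\begin{proposition}\label{prop:moduli}
Fix a bundle and $A>0$, and let $\Sol$ be the set of solutions of total mass
less than $A$. For small $\eta$, the set $\Sol$ lies in $\Be(M_\eta)$ and is
locally a finite-dimensional complex analytic set. For $A'<A$, the solutions
of mass at most $A'$ form a compact set modulo $\G$. The function $\gamma$
is locally constant on $\Sol$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many balls $V\Subset U$ and apply Theorem
\ref{theo:extension} (i) to the functions $e^{\gamma k}P/s$. This shows
that, for small $\eta$, all elements of $\Sol$ and of $\G$ extend to
$M_{2\eta}$.

Let $P_0\in\Sol$. Evaluating \eqref{eq:solution} at a point where
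$P_0\ne0$ defines $\gamma$ as a holomorphic function near $P_0$ in
$\Be(M_\eta)$. Apply Theorem \ref{theo:extension} (ii) on each ball, patch
the resulting sections by a measurable partition of $M$, and project
orthogonally onto the holomorphic sections. We obtain a holomorphic map
$$\E:\Be(M_\eta)\to\Be(M_{(1+c)\eta}),$$
defined near $P_0$, which extends every solution. Restriction from the
larger tube to the smaller is a compact operator. Hence
$P\mapsto P-\E(P)|_{M_\eta}$ has Fredholm derivative, and its zero set near
$P_0$ lies in a finite-dimensional complex submanifold. In this submanifold,
$\Sol$ is defined by the holomorphic equations \eqref{eq:solution}.

By Theorem \ref{theo:divisors} and Lemma \ref{lem:gauge}, a sequence of mass
at most $A'$ has a subsequence which converges modulo $\G$ on some thin
tube. The constant $c$ does not depend on the width of the tube. So finitely
many applications of the maps $\E$, taken at the limit, give convergence in
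$\Be(M_\eta)$.

Let $\Sol'$ be the union of those irreducible components of $\Sol$ on which
$\gamma$ is not constant. It is closed in $\Sol$ and $\G$-invariant. If it
were not empty, then by \eqref{eq:mass} and compactness $\Re\gamma$ would
attain its minimum on $\Sol'$. This contradicts the open mapping theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:finite}]
By Theorem \ref{theo:divisors} and Lemma \ref{lem:gauge}, the harmonic
divisors of bounded mass belong to finitely many bundles. By Proposition
\ref{prop:moduli} and \eqref{eq:mass} they have finitely many masses.

(i) The mass of the fibre $F_w$ is continuous in $w$, hence constant. By
\eqref{eq:coarea}, the energy is this mass multiplied by the area of $N$.

(ii) Suppose that $\phi_j$ are non-constant and lie in distinct path
components. If $Q_j$ is a solution defining the fibre over $\infty$, then
$\phi_jQ_j$ is a solution of the same mass. After passing to a subsequence,
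$$\phi_j=t_ju_jP_j/Q_j,\qquad P_j\to P,\quad Q_j\to Q\quad\text{in }\Sol,$$
with $t_ju_j\in\G$. Multiplication by a constant changes neither the energy
nor the path component, so we may take $t_j=1$. On a ball where $PQ\ne0$,
the energy bound gives an $L^2$-bound for $du_j/u_j$. Harmonic $1$-forms are
real analytic and form a finite-dimensional space. Hence a subsequence of
the $u_j$ converges, and we absorb $u_j$ into $P_j$.

Consider the pairs near $(P,Q)$ in $\Sol\times\Sol$ which have no common
zero on $M$ and whose quotient is a harmonic morphism. The second condition
is analytic. The first describes the complement of the image of a real
analytic set under a proper projection. So these pairs form a subanalytic
set, and in a compact semianalytic neighbourhood of $(P,Q)$ it has finitely
many path components, see \cite{BM}. This is a contradiction.

(iii) Here $\G=\cn^*$. For each bundle, the solutions of mass at most
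$E/4\pi$, taken modulo $\cn^*$, form a compact complex space. Evaluation at
a point of $M$ defines a holomorphic section of the dual of its tautological
line bundle. By the Cartan--Serre theorem these sections span a
finite-dimensional space. Therefore so do the solutions.
\end{proof}

Every stable harmonic map from a compact manifold to $S^2$ is a harmonic
morphism, see \cite{BBB,Che}. This gives the following.

\begin{corollary}
The stable harmonic maps $M\to S^2$ of energy at most $E$ have finitely many
energies and lie in finitely many homotopy classes.
\end{corollary}

\section{The non-compact case}

In this section we assume that $M$ has a \emph{strictly convex exhaustion},
that is, a smooth proper function $f$ which is bounded below and has
positive definite Hessian. This holds for convex domains in $\rn^m$ and for
Cartan--Hadamard manifolds, in particular for all symmetric spaces of
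non-compact type.

\begin{theorem}\label{theo:hartogs}
Let $M$ be a real analytic Riemannian manifold of dimension $m\ge3$ with a
strictly convex exhaustion. Let $K\subset M$ be compact with connected
complement, and let $N$ be a Riemann surface other than $S^2$. Then every
harmonic morphism $\phi:M\setminus K\to N$ extends to a harmonic morphism
$M\to N$.
\end{theorem}

The function $1/z$ on $\cn\setminus\{0\}$ and the radial projection
$\rn^3\setminus\{0\}\to S^2$ show that the conditions on $m$ and $N$ are
needed.

The function $f$ has a single critical point, so its sublevel sets
$B_s=\{f<s\}$ are balls. We normalize $f$ so that $B_0$ is non-empty and
contains $K$.

\begin{lemma}\label{lem:convex}
Let $D$ be a harmonic divisor on $M$ or on $M\setminus\bar B_0$. If $f$ is
bounded on $|D|$, then $D=0$. Every harmonic divisor on $M$ satisfies
$$\mu_D(B_1)\le C\mu_D(B_2\setminus B_1),$$
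where $C$ is independent of $D$.
\end{lemma}

\begin{proof}
We use Theorem \ref{theo:stationary} with $X=\beta(f)\grad f$. Then
$$\dv_ZX=\beta'(f)\,|\grad_Zf|^2+\beta(f)\trace_Z\nabla df,$$
and the trace is positive since $m\ge3$. For the first claim we take
$\beta=1$ on $M$. On $M\setminus\bar B_0$ we take $\beta$ non-decreasing and
vanishing exactly on $(-\infty,\varepsilon]$, with $\varepsilon>0$
arbitrary. For the second claim we take a cut-off function between the
levels $1$ and $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hartogs}]
The set $M\setminus\bar B_0$ is simply connected, so on it $\phi$ lifts to
the universal cover of $N$, which is $\cn$ or a disc. By the maximum
principle and real analyticity, it is enough to extend a non-constant
harmonic morphism $\phi:M\setminus\bar B_0\to\cn$.

\smallskip
\emph{Step 1: Filled fibres.} Let $W$ be the set of those $w\in\cn$ for
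which some harmonic divisor $D_w$ on $M$ agrees with the fibre $F_w$ outside
a compact set. If two harmonic divisors agree near infinity, we may remove
their common part and apply Lemmas \ref{lem:basic} (i) and \ref{lem:convex}
to the remainders. This shows that $D_w$ is unique and equals $F_w$ on all
of $M\setminus\bar B_0$.

Every $w\notin\phi(\partial B_1)$ belongs to $W$, since we can extend
$F_w$ by zero over $B_1$. If $w_j\in W$ and $w_j\to w$, then the $D_{w_j}$
have locally bounded mass by Lemma \ref{lem:convex}. By Theorem
\ref{theo:divisors}, $w\in W$ and a subsequence converges to $D_w$. So $W$
is closed.

By Lemma \ref{lem:basic} (ii) and the Dirichlet problem on $B_4$, the
divisor $D_w$ has a unique log-harmonic defining function $P_w$ on $B_4$
such that
$$P_w=(\phi-w)\,e^{h_w}\quad\text{on }B_4\setminus\bar B_0,$$
where $h_w$ is harmonic and vanishes on $\partial B_4$. For large $|w|$ the
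function $P_w$ has no zeros. Then $h_w=H_w-\log(1-\phi/w)$ on
$B_4\setminus B_1$, where $H_w$ is the harmonic function on $B_4$ with
boundary values $\log(1-\phi/w)$. Hence
\begin{equation}\label{eq:decay}
h_w\to0\quad\text{on }B_4\setminus B_1\quad\text{as }w\to\infty.
\end{equation}

If $w_j\to w$ and $D_{w_j}\to D_w$, then $h_{w_j}\to h_w$, and
$P_{w_j}\to P_w$ on a complex neighbourhood of $\bar B_3$. This follows as
in Lemma \ref{lem:gauge}: we use $\phi-w_j$ as the defining function near
$\partial B_4$, and solve the Poisson equation with zero boundary values.

\smallskip
\emph{Step 2: Holomorphic dependence.} Let $w_0$ be a limit of points
$w_j\ne w_0$ of $W$. We show that $W$ contains a neighbourhood of $w_0$ on
which $h_w$ depends holomorphically on $w$. After passing to a subsequence,
we have $P_{w_j}\to P_{w_0}$ in $\mathcal H=\Be((B_3)_\eta)$ for all small
$\eta$.

For $(w,P)$ near $(w_0,P_{w_0})$ in $\cn\times\mathcal H$ we define a
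continuous function $b(w,P)$ on $\partial B_1$, as follows. Near each point
of $\partial B_1$ choose a chart and a small vector $e$ such that
$\phi\ne w_0$ on the circles $\{x+\zeta e\ |\ |\zeta|=1\}$. Take the mean of
$P/(\phi-w)$ over these circles and patch by a partition of unity. Then take
the logarithm which is close to $h_{w_0}$. The map $b$ is holomorphic, and
$b(w_j,P_{w_j})=h_{w_j}|_{\partial B_1}$ for large $j$ by Theorem
\ref{theo:linear} and the mean value property.

Let $h(w,P)$ be the harmonic function on $B_4\setminus\bar B_1$ which equals
$b(w,P)$ on $\partial B_1$ and zero on $\partial B_4$. Let $\mathcal A$ be
the set of pairs $(w,P)$ such that
$$P\text{ is log-harmonic}\quad\text{and}\quad
P=(\phi-w)\,e^{h(w,P)}\ \text{ on }B_3\setminus\bar B_1.$$
These equations are holomorphic. If $(w,P)\in\mathcal A$, then $w\in W$,
$P=P_w$ and $h(w,P)=h_w$. Conversely, $(w_j,P_{w_j})\in\mathcal A$ for large
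$j$.

Take $\E$ from Theorem \ref{theo:extension} (ii), with $U=B_3$ and
$V=B_{5/2}$. Consider the function on $(B_3)_\eta$ which equals $\E(P)$ on
$(B_2)_\eta$ and $(\phi-w)e^{h(w,P)}$ elsewhere. Let $\mathcal K(w,P)$ be
its orthogonal projection to $\mathcal H$. If $\eta$ is small, each of the
two pieces is holomorphic on a fixed neighbourhood of the closure of the set
where it is used. For the second piece this follows from Theorem
\ref{theo:linear}. Thus $\mathcal K$ is holomorphic with compact derivative.
Since $P=\mathcal K(w,P)$ on $\mathcal A$, the set $\mathcal A$ is a
finite-dimensional analytic set near $(w_0,P_{w_0})$.

This point is not isolated, so there is a non-constant holomorphic disc in
$\mathcal A$ through it, which we may take to be injective. The projection
$(w,P)\mapsto w$ is injective on $\mathcal A$. It therefore maps the disc
biholomorphically onto a neighbourhood of $w_0$, which proves the claim.

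\smallskip
\emph{Step 3: Conclusion.} The set of accumulation points of $W$ is
non-empty, closed and open. So $W=\cn$, and $w\mapsto h_w(x)$ is an entire
function for each $x\in B_4\setminus\bar B_1$. By \eqref{eq:decay} and
Liouville's theorem it vanishes. Hence $P_w+w$ is a real analytic extension
of $\phi$ to $B_4$. By the identity theorem it is a harmonic morphism.
\end{proof}

\appendix
\section{}\label{app:A}

Here we derive a conservation law for log-harmonic functions and use it to
prove Theorem \ref{theo:stationary}. We work in a complexified chart with
$\|a-I\|\le1/2$, and sum over repeated indices. Let $P$ be holomorphic with
$L\log P=0$, and put
$$v=\log|P|,\qquad T_{jk}=\partial_j\bar\partial_kv,\qquad t=T_{jj}.$$
Then $T$ is a non-negative Hermitian matrix of measures, and $t$ is a
constant multiple of the volume measure of the zero divisor of $P$. We
define
$$S_{ji}=\overline{a^{ik}}\,T_{jk},\qquad
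\nu=(\Re a^{jk})\,T_{jk},\qquad \omega=-(\Im a^{jk})\,T_{jk}.$$
The measures $\nu$ and $\omega$ are the real and imaginary parts of
$S_{jj}$, and $t/2\le\nu\le2t$.

\begin{lemma}\label{lem:law}
In the sense of distributions,
\begin{align}
\partial_{x_j}\nu-2\,\partial_{x_i}\Re S_{ji}&=-\partial_{y_j}\omega,
\label{eq:A1}\\
\partial_{y_j}\nu&=\partial_{x_j}\omega-2\,\partial_{x_i}\Im S_{ji},
\label{eq:A2}\\
2\nu&=\partial_{x_i}\big(\Re a^{ij}\,\partial_{x_j}v
+\Im a^{ij}\,\partial_{y_j}v\big).\label{eq:A3}
\end{align}
\end{lemma}

\begin{proof}
We first show that $Lv=0$. For
$v_\varepsilon=\frac12\log(|P|^2+\varepsilon)$, the equation
$P\,LP=a^{ij}\partial_iP\,\partial_jP$ gives
$$Lv_\varepsilon=\frac{\varepsilon\,\bar P\,LP}{2(|P|^2+\varepsilon)^2},
\qquad
|Lv_\varepsilon|\le\frac{\varepsilon\,|\partial P|^2}{(|P|^2+\varepsilon)^2}
=2\,\partial_j\bar\partial_jv_\varepsilon.$$
So $Lv$ is a measure with $|Lv|\le2t$, and it suffices to consider regular
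points of $\{P=0\}$. There $P=\zeta^k$ for a holomorphic coordinate $\zeta$.
Then $Lv_\varepsilon$ is the product of a fixed holomorphic function, the
factor $\bar\zeta/\zeta$, and a radial approximate identity in $\zeta$.
Averaging over $\arg\zeta$ shows that it tends weakly to zero.

Applying $\partial_j$ to the conjugate of $Lv=0$ gives
$\bar\partial_iS_{ji}=0$. As $\bar a$ is antiholomorphic, we also have
$\partial_iS_{ji}=\partial_jS_{ii}$. Adding these, we get
$\partial_{x_i}S_{ji}=\partial_j(\nu+i\omega)$. The real and imaginary parts
of this identity are \eqref{eq:A1} and \eqref{eq:A2}. Finally,
\eqref{eq:A3} is twice the real part of
$\partial_{x_i}(a^{ij}\partial_jv)=Lv+a^{ij}T_{ji}$.
\end{proof}

Let $\chi(y)$ be a smooth probability density of compact support and put
$\chi_s(y)=s^{-m}\chi(y/s)$. For a measure $\sigma$ we denote by $\sigma_s$
the image of $\chi_s\sigma$ under the projection $x+iy\mapsto x$.

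\begin{lemma}\label{lem:transport}
As $s\to0$ we have $\nu_s\to\pi\mu_P$ weakly. Furthermore, there is a
constant $C_0=C_0(m)$ with the following property. If $P$ is holomorphic on
$\{|x|<r+C_0+2,\ |y|<1\}$, then
$$t(\{|x|<r\}\times Y)\le2\pi\,|Y|\;\mu_P(\{|x|<r+C_0+1\})$$
for every open subset $Y$ of $\{|y|<1\}$.
\end{lemma}

\begin{proof}
For a test function $\psi(x)$, equation \eqref{eq:A3} gives
$$2\int\psi\,d\nu_s=\int v\,\Big(\chi_s\,\partial_{x_j}(\Re a^{ij}\,\psi_{x_i})
+\psi_{x_i}\,\partial_{y_j}(\Im a^{ij}\,\chi_s)\Big)\,dx\,dy.$$
As in Lemma \ref{lem:basic} (iv), the map $y\mapsto v(\cdot+iy)$ is
continuous in $L^1_{loc}$. So the first term tends to
$2\pi\int\psi\,d\mu_P$. In the second we may replace $v$ by $v(x+iy)-v(x)$.
Its kernel is $O(s^{-m})$, because $\Im a=O(|y|)$. Hence this term tends to
zero.

Now let $\chi$ be supported in $Y$. We have
$\partial_s\chi_s=-\partial_{y_j}(y_j\chi_s/s)$, and $|y|/s\le1$ on the
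support of $\chi_s$. Thus \eqref{eq:A2} gives
$$\Big|\frac d{ds}\int\psi\,d\nu_s\Big|\le C_0\int|\nabla\psi|\,d\nu_s
\qquad\text{for }0<s\le1.$$
Let $\beta$ be a non-increasing cut-off function between $r$ and $r+1$. It
follows that $\int\beta(|x|-C_0(1-s))\,d\nu_s$ is non-increasing in $s$.
Compare $s=1$ with $s\to0$, and let $\chi$ approach the normalized
characteristic function of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:stationary}]
Write $\mu=\mu_D$. Along a sequence $s\to0$, the measures $(2\Re S_{ji})_s$
converge to $\pi\,\Pi^i_j\,\mu$. Here $\Pi$ is a field of endomorphisms
which are $g$-symmetric, non-negative and of trace two. We test
\eqref{eq:A1} with $\chi_s(y)X^j(x)$. We have
$|\omega|\le C|y|(|\partial a(x)|+|y|)\,\nu$, and $|y||\nabla\chi_s|$ is at
most a constant times $\tilde\chi_s$ for another density $\tilde\chi$. So
Lemma \ref{lem:transport} yields
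\begin{equation}\label{eq:variation}
\Big|\int(\delta^i_j-\Pi^i_j)\,\partial_{x_i}X^j\,d\mu\Big|
\le C\int|X|\,|\partial a|\,d\mu.
\end{equation}

The usual proof of the monotonicity formula by radial vector fields, see
\cite[\S17]{Sim}, needs only \eqref{eq:variation}, $\Pi\ge0$ and
$\trace\Pi=2$. Hence balls of radius $r$ have mass $O(r^{m-2})$, locally
uniformly. The real analytic set $|D|$ is polar, so its dimension is at most
$m-2$. Therefore $|D|\setminus Z$ has dimension at most $m-3$ and carries no
mass.

Near a point of $Z$ we insert $X=uX_0$ in \eqref{eq:variation}, where the
function $u$ vanishes on $Z$ and $X_0$ is arbitrary. This gives
$\Pi\grad u=\grad u$ almost everywhere. Being non-negative and of trace two,
$\Pi$ is the orthogonal projection onto the normal plane of $Z$. Now
\eqref{eq:variation} shows that
$$\int\dv_ZX\,d\mu=\int g(H,X)\,d\mu$$
for a vector field $H$ which does not depend on the chart. In every chart
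considered here, $|H|\le C|\partial g|$ almost everywhere. Using normal
coordinates centred at the points of a countable dense set, we get $H=0$.
\end{proof}

\section{}\label{app:B}

Here we prove Theorem \ref{theo:extension}. Wherever $P$ has no zeros,
$\log P$ solves a linear equation and can be continued by Theorem
\ref{theo:CK}. We show that there are enough such places for Hartogs' lemma
to give the rest. We keep the notation of Appendix \ref{app:A} and put
$$G=\{x+iy\ |\ |x|<3,\ |y|<1\}.$$

\begin{lemma}\label{lem:step}
For every $A>0$ there are $\varepsilon,c_1>0$ with the following property.
Suppose that $\|a-I\|\le\varepsilon$ on $\{|x|<3,\ |y|<2\}$, that $P$ is
holomorphic on $G$ with $L\log P=0$, and that
$$t(\{|x|<3\}\times Y)\le A|Y|\qquad\text{for all open }Y\subset\{|y|<1\}.$$
Then there are finitely many Cauchy discs $\Gamma_\alpha\subset G$, free of
zeros of $P$, such that the following holds. If $F$ is holomorphic on $G$,
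and its germ at the centre of each $\Gamma_\alpha$ continues to
$\hat\Gamma_\alpha$, then $F$ extends to the ball $|z-ie_1|<c_1$.
\end{lemma}

By Theorem \ref{theo:CK}, applied to $\log P$, we may take $F=P$.

\begin{proof}
Constants denoted by $C$ depend only on $m$. For a small number $r$, to be
fixed below, put
$$\rho=r^{3/2},\qquad d=\delta\rho/4,\qquad q_1=i(1-d),$$
so that $r^2\ll d\ll r$. We write $z=(z_1,z')$ and define
\begin{align*}
Y_0&=\{|y_1-1+d|\le d/2,\ |y'|\le3r\},&\Sigma&=\{|x|\le4r\}\times Y_0,\\
Y&=\{|y_1-1+d|<3d/4,\ |y'|<4r\}.
\end{align*}
As $r^2\ll d$, the closure of $Y$ lies in the open unit ball.

\smallskip
\emph{The mass of $\Sigma$.} Let $\beta$ be a non-increasing cut-off
function between $1$ and $2$, and put
$$X(x)=x\int_{4r}^1s^{1-m}\beta(|x|/s)\,ds.$$
For every non-negative symmetric matrix $\Pi$ of trace two, direct
differentiation gives
$$\dv X-\trace(\Pi\,DX)\ \ge\ (4r)^{2-m}\beta(|x|/4r)-\beta(|x|).$$
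We test \eqref{eq:A1} with $\chi(y)X(x)$, where $0\le\chi\le1$ is supported
in $Y$ and equals one on $Y_0$. If $a=I$, then $\nu=t$, $\omega=0$ and
$2\Re S=\Pi t$ with $\Pi$ as above. In this case we obtain
$t(\Sigma)\le(4r)^{m-2}A|Y|$. In general the same computation has an error
of at most $\varepsilon A$ times a constant depending on $r$. So, if
$\varepsilon$ is small in terms of $r$,
\begin{equation}\label{eq:slab}
t(\Sigma)\le CA\,d\,r^{2m-3}.
\end{equation}

\smallskip
\emph{Most Cauchy discs have no zeros.} Let $B'=\{|z'|<r\}\subset\cn^{m-1}$.
We call $z'\in B'$ \emph{bad} if $P$ has a zero on the Cauchy disc of radius
$\rho$ with centre $(q_1,z')$. Choose a maximal $\rho$-separated set of
zeros of $P$ in $\{q_1\}\times\{|z'|<2r\}$, with $n$ elements. The balls of
radius $d/2$ about them are disjoint and lie in $\Sigma$. By Lelong's lower
bound for the volume of an analytic set, $n\,d^{2m-2}\le C\,t(\Sigma)$.

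The bad set is covered by $n$ balls of radius $C\rho$. By \eqref{eq:slab},
it occupies a proportion of $B'$ which is at most $CA\,d/r$. We fix $r$ so
that this is less than $1/2$. There are then finitely many Cauchy discs
$\Gamma_\alpha$, free of zeros, such that the projections of the polydiscs
$\hat\Gamma_\alpha$ cover at least half of $B'$. These polydiscs have radius
$\delta\rho=4d$.

\smallskip
\emph{Hartogs' lemma.} Let $F$ be as in the statement and expand
$$F(z)=\sum_kf_k(z')\,(z_1-q_1)^k,\qquad|z'|<2r.$$
The plurisubharmonic functions $\frac1k\log|f_k|$ are uniformly bounded
above. Their upper limit is at most $-\log(3d/4)$ everywhere, and at most
$-\log(4d)$ on the projections of the $\hat\Gamma_\alpha$. If $|z'|$ is less
than a small multiple of $r$, these projections cover at least $9/20$ of the
ball $z'+B'$. The sub-mean value inequality and Fatou's lemma then give
$$\limsup_k\frac1k\log|f_k(z')|
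\le-\frac9{20}\log(4d)-\frac{11}{20}\log\frac{3d}4<-\log\frac{3d}2.$$
By Hartogs' lemma, the series converges locally uniformly for such $z'$ and
$|z_1-q_1|<3d/2$. This region is convex and contains a ball about $ie_1$
whose radius $c_1$ depends only on $A$ and $m$. Since $G$ is convex, the
series extends $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:extension}]
Choose $V\Subset V'\Subset U$. By Theorem \ref{theo:stationary} and the
monotonicity formula, the small geodesic balls $B(p,r)$ with $p\in V'$ have
mass at most $CAr^{m-2}$. Put $\Lambda=C_0+6$, and suppose that $P_0$ is
holomorphic on the tube $B(p,\Lambda\eta)_\eta$.

We use complexified normal coordinates at $p$, divided by $\theta\eta$,
where $1/2\le\theta<1$. As $\eta\to0$, we have $a\to I$ and
$\exp_x(iy)\to x+iy$ in these coordinates, uniformly in $p$. Lemma
\ref{lem:transport} provides the hypothesis of Lemma \ref{lem:step}, with a
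constant independent of $p$, $\eta$ and $\theta$. We apply Lemma
\ref{lem:step} with $e_1$ running through a sufficiently fine finite net of
unit vectors. This extends $P_0$ to $\{|x|<c_1/2,\ |y|<1+c_1/2\}$. Now fix
$\theta$ with $\theta(1+c_1/2)>1$. We obtain a constant $c>0$ such that, for
all sufficiently small $\eta$,
\begin{equation}\label{eq:gain}
P_0\ \text{ extends from }\ B(p,\Lambda\eta)_\eta\ \text{ to }\
B(p,2c\eta)_{(1+2c)\eta}.
\end{equation}
The extensions for different $p$ agree, since every component of an
intersection of tubes meets $M$.

(i) The function $P_0$ is holomorphic on some very thin tube over $V'$. Each
use of \eqref{eq:gain} multiplies the width $\eta$ by $1+2c$ and shrinks the
base by at most $\Lambda\eta$. The total loss before the width reaches
$2\eta_0$ is a geometric sum of size $O(\eta_0)$, whatever the initial
width. If $\eta_0$ is small, we arrive at a tube of width $2\eta_0$ over a
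fixed neighbourhood of $\bar V$. The volume bound follows from Lemma
\ref{lem:transport}.

(ii) Cover $\bar V$ by finitely many balls $B(p,2c\eta)$, and let
$\Gamma_\alpha\subset U_\eta$ be all the Cauchy discs used for them in
\eqref{eq:gain}. In the Hilbert space
$$\Be(U_\eta)\oplus\bigoplus_\alpha\Be(\hat\Gamma_\alpha),$$
let $\mathcal C$ be the closed subspace of those tuples $(F,F_\alpha)$ for
which $F_\alpha$ and $F$ have the same germ at the centre of
$\Gamma_\alpha$. By Lemma \ref{lem:step}, every such $F$ extends to a
neighbourhood of the closure of $V_{(1+c)\eta}$. This defines a linear map
$\mathcal C\to\Be(V_{(1+c)\eta})$, which is bounded by the closed graph
theorem. Let $\Phi$ be its composition with the orthogonal projection onto
$\mathcal C$.

If $P$ is close to $P_0$ in $\Be(U_\eta)$, then it has no zeros on the
compact sets $\Gamma_\alpha$. Let $u_\alpha(P)$ be the solution of $Lu=0$ on
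$\hat\Gamma_\alpha$ which has the same Cauchy data on $\Gamma_\alpha$ as
$\log P$. By Theorem \ref{theo:CK}, the map
$$\E(P)=\Phi\big(P,\ (e^{u_\alpha(P)})_\alpha\big)$$
is holomorphic. If $P$ is log-harmonic, then the tuple lies in $\mathcal C$
by uniqueness for the Cauchy problem, and so $\E(P)$ extends $P$.
\end{proof}

\end{document}
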